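\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate,hyperref}
\def\R{\mathbb{R}}
\def\M{\mathcal{M}}
\def\N{\mathcal{N}}
\def\LL{\mathcal{L}}
\def\CC{\mathcal{C}}
\def\bC{\mathbf{C}}
\def\II{\mathrm{II}}
\def\rr{\mathfrak{r}}
\def\e{\varepsilon}
\def\z{\zeta}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]
\numberwithin{equation}{section}

\title[Smooth soliton models for MCF]{Smooth soliton models for singularities and ancient solutions of mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension, each singularity at the first singular time of a compact embedded mean curvature flow in $\R^{n+1}$ has a smooth, non-flat soliton as a smooth blow-up limit. Either all of its tangent flows are smooth shrinkers of multiplicity one, or a complete, non-flat minimal hypersurface bubbles off. We also prove that every non-flat, embedded ancient solution of finite entropy has a smooth, non-flat shrinker, translator or minimal hypersurface as a limit. In particular, such solutions in slabs have translating or minimal limits. No convexity, symmetry or curvature hypothesis is made.
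\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A family $\{\Sigma_t\}_{t\in I}$ of hypersurfaces of $\R^{n+1}$, $n\geq2$, moves by mean curvature flow if its normal velocity is its mean curvature vector $\vec H$. Our solutions are always smooth and properly embedded, and we identify a solution with its track $\M=\bigcup_t\Sigma_t\times\{t\}$, a closed subset of $\R^{n+1}\times I$. We write $r^{-1}(\M-X)$ for the solution obtained by moving the spacetime point $X$ to the origin and dilating parabolically by $r^{-1}$. A solution is \emph{ancient} if $I=(-\infty,T)$. The basic examples are the \emph{solitons}: shrinkers ($\vec H=x^\perp/2t$), translators ($\vec H=v^\perp$ with $v\neq0$) and minimal hypersurfaces ($\vec H=0$).

The study of the flow is guided by the expectation that solitons are the building blocks of singularities and of ancient solutions. Huisken's monotonicity formula \cite{Hu} confirms this for type-I singularities. In general, however, it produces only a weak shrinker, the \emph{tangent flow} \cite{Il}, which might be singular or might be a hyperplane with multiplicity. In the latter case the singularity has left no geometric trace. Tangent flows are known to be smooth and of multiplicity one for mean convex flows \cite{Wh00,Wh03}, for surfaces in $\R^3$ \cite{Il,BK} (see also \cite{LW}) and, in higher dimensions, under a bound for the total curvature \cite{HW}. They are not always smooth. Vel\'azquez \cite{Ve} found flows whose tangent flow is a Simons cone, and in these examples a smooth minimal hypersurface appears at a smaller scale \cite{Ve,GS}. Uniqueness of tangent flows which are minimal cones is studied in \cite{FH}.

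To our knowledge, it has been open for every $n\geq3$ whether a general singularity has any non-flat soliton as a model, even a singular one. We show that there is always a smooth one. Below, \emph{smooth convergence} means that the flows are locally finite unions of graphs, each of which converges in $C^\infty$. The limit may have multiplicity unless we say otherwise.

\begin{theorem}\label{thm:singular}
Let $\{\Sigma_t\}_{t\in[0,T)}$ be a compact, embedded solution of mean curvature flow in $\R^{n+1}$ and let $X_0=(x_0,T)$ be a singular point. At least one of the following holds.
\begin{enumerate}
\item Every sequence $r_i\to0$ has a subsequence along which $r_i^{-1}(\M-X_0)$ converges smoothly in $\{t<0\}$, with multiplicity one, to a smooth, non-flat shrinker.
\item There are $X_i\to X_0$ and $r_i\to0$ such that $r_i^{-1}(\M-X_i)$ converges smoothly in $\R^{n+1}\times\R$ to a smooth, properly embedded, non-flat minimal hypersurface of bounded curvature.
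\end{enumerate}
\end{theorem}

So a smooth minimal bubble is the only possible obstruction, in any dimension, both to the smoothness of tangent flows and to Ilmanen's multiplicity one conjecture at the first singular time. We do not prove that conjecture. Alternative (2) is impossible if, for instance, the scalar curvature of $\Sigma_t$ is bounded from below.

For ancient solutions, hyperplanes with multiplicity really do occur. They are the blow-downs of the collapsing convex solutions, which lie in slabs \cite{Wa}. Bourni, Langford and Tinaglia \cite{BLT} showed that the edge of their ancient pancake is asymptotic to a Grim hyperplane, and asymptotic translators have since been found on general collapsing convex solutions \cite{BLT2,BLL}. Like the corresponding result for type-II singularities \cite{HS}, these theorems rest on Hamilton's Harnack inequality \cite{Ha}, and hence on convexity. Without convexity, translators have been found when $n=1$ \cite{CSSZ} and when the blow-down is a round cylinder \cite{BL}, in the course of complete classifications. Our second theorem requires only finite entropy, that is, bounded area ratios.

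\begin{theorem}\label{thm:ancient}
Let $\M$ be a non-flat ancient solution of finite entropy in $\R^{n+1}$. At least one of the following holds.
\begin{enumerate}
\item Every sequence $r_i\to\infty$ has a subsequence along which $r_i^{-1}\M$ converges smoothly in $\{t<0\}$ to a smooth, non-flat shrinker.
\item There are $X_i$ and $r_i>0$ such that $r_i^{-1}(\M-X_i)$ converges smoothly in $\R^{n+1}\times\R$ to a smooth, non-flat translator or minimal hypersurface of bounded curvature.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:slab}
Let $\{\Sigma_t\}$ be a non-flat ancient solution of finite entropy and bounded curvature which lies in a slab. Then there are $t_i\to-\infty$ and $x_i\in\R^{n+1}$ such that $\{\Sigma_{t+t_i}-x_i\}$ converges smoothly to a non-flat translator or minimal hypersurface.
\end{corollary}

The sphere, the Grim hyperplane and the catenoid show that all three kinds of soliton are needed in Theorem \ref{thm:ancient}. Both theorems depend on the following result, whose proof occupies Sections \ref{sec:limits}--\ref{sec:planes}.

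\begin{theorem}\label{thm:bubble}
Let $\M^i$ be solutions on $(-1,1)$ with uniformly bounded entropy such that
\[
\int_{-1}^1\int_{\Sigma^i_t\cap B_1}H^2\to0\,.
\]
Suppose that the curvature of $\M^i$ tends to infinity at points which tend to the origin. Then, along a subsequence, there are $X_i\to0$ and $r_i\to0$ such that $r_i^{-1}(\M^i-X_i)$ converges smoothly to a smooth, properly embedded, non-flat minimal hypersurface of bounded curvature.
\end{theorem}

This cannot be proved by rescaling where the curvature is largest, since the hypothesis says nothing about $H$ at that scale. We argue instead that, in the absence of bubbles, each concentration of curvature must dissipate area at a definite rate, while the surrounding flow cannot supply area at that rate. The translators of Theorem \ref{thm:ancient} come from a separate integral identity, \eqref{eq:identity}, which takes the place of the Harnack inequality.

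Several ideas are borrowed. Bamler and Kleiner \cite{BK} control by dissipation the regions which resemble neither sheets nor minimal surfaces. Section \ref{sec:cones} uses Simon's \L ojasiewicz method \cite{Si83}, weighted estimates in the spirit of \cite{Si93,Ma}, and the flux argument for extended gradient systems \cite{GSl}. Our use of the weighted monotonicity formula in Section \ref{sec:planes} is close to that of \cite{DGS}, and the instability argument in Section \ref{sec:singularities} is as in \cite{LW}. Exponentially weighted energies were used to detect travelling waves of reaction--diffusion equations by Gallay and Risler \cite{GR}.

\section{Limits of flows}\label{sec:limits}

For $X=(x,t)$ set $|X|=\max\{|x|,|t|^{1/2}\}$, $P(X,r)=\{Y:|Y-X|<r\}$ and $P_r=P(0,r)$. These cylinders extend both forwards and backwards in time. Let $\Phi_X$ be Huisken's backward heat kernel centred at $X$, extended by zero to later times. A \emph{flow} is a solution on an open interval whose entropy $\sup_{X,t}\int_{\Sigma_t}\Phi_X$ is at most a fixed number $\lambda$. Constants may depend on $n$ and $\lambda$. Given a flow, with unit normal $\nu$ and second fundamental form $\II$, define
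\[
d\mu=d\mathcal H^n|_{\Sigma_t}dt,\quad \omega=H^2\mu,\quad \rr(X)=\inf_{Y\in\M}\big(|X-Y|+|\II(Y)|^{-1}\big).
\]
The \emph{curvature scale} $\rr$ is positive and $1$-Lipschitz.

Let $\frac d{dt}$ be the derivative along normal trajectories and set $\square=\frac d{dt}-\Delta$. An ambient function satisfies $\frac{d\psi}{dt}=\partial_t\psi+D\psi\cdot\vec H$ and $\square\psi=\partial_t\psi-\tr_\Sigma D^2\psi$. For $\psi$ of compact support and $u\in C^\infty(\M)$,
\begin{gather}
\int\psi\,d\omega=\int\frac{d\psi}{dt}\,d\mu\,,\label{eq:energy}\\
-\int\psi\,\square u\,d\mu=\int u\big(\partial_t\psi+\tr_\Sigma D^2\psi+2D\psi\cdot\vec H-H^2\psi\big)d\mu\,.\label{eq:parts}
\end{gather}
We have $\mu(P(X,r))\leq Cr^{n+2}$ and, by \eqref{eq:energy}, $\omega(P(X,r))\le Cr^n$ when the flow is defined in $P(X,2r)$. For $u,\psi\geq0$, \eqref{eq:parts} gives
\begin{equation}\label{eq:Q}
-\int\psi\,\square u\,d\mu\leq\int u\,\mathcal Q\psi\,d\mu,\qquad \mathcal Q\psi:=\partial_t\psi+\tr_\Sigma D^2\psi+\frac{(D\psi\cdot\nu)^2}{\psi}\,.
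\end{equation}
Recall that $\mathcal Q\Phi_X=0$ \cite{Hu}.

Any sequence of flows has a subsequence along which $\mu$ (as a measure on positions and tangent planes), $\vec H\mu$, $\omega$ and $\rr$ all converge. We call the resulting collection a \emph{limit} and keep the same notation for it. The identity \eqref{eq:energy} persists for ambient $\psi$, and $H^2\mu\le\omega$. Outside the \emph{singular set} $Z=\{\rr=0\}$ the convergence is smooth, and the limit is locally a union of ordered graphs. If these satisfy one of the soliton equations then, by the strong maximum principle, they form an embedded hypersurface with multiplicity. A limit with $Z=\emptyset$ which is defined for all time is flat if and only if $\rr\equiv\infty$.

\begin{lemma}\label{lem:pick}
Suppose that a limit is defined for all time, is not flat, has $Z=\emptyset$ and satisfies $\vec H=v^\perp$ for some $v\in\R^{n+1}$. Then some limit of its translates and dilates has the same properties, with $v$ replaced by a multiple of $v$, and has bounded curvature.
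\end{lemma}
\begin{proof}
By point picking, there are $X_j$ such that $\rr(X_j)\le\rr(0)$ and $\rr\geq\rr(X_j)/2$ on $P(X_j,j\rr(X_j))$. Rescale about $X_j$ so that $\rr(X_j)=1$.
\end{proof}

We call a limit \emph{static} if it is defined for all time and $\omega=0$.

\begin{lemma}\label{lem:static}
A static limit is given by a time independent, stationary, integral varifold $V$. The time slices converge to $V$ as measures and locally in Hausdorff distance, locally uniformly in time.
\end{lemma}
\begin{proof}
For $\phi\in C^1_c(\R^{n+1})$, the total variation of $t\mapsto\int_{\Sigma_t}\phi$ on bounded intervals tends to zero. So the area measures converge, locally uniformly in $t$, to a fixed measure. Allard's compactness theorem \cite{Al} applies at almost every time and identifies it with $V$. By Huisken's monotonicity formula, $V$ has density at least one at any limit of points of the flows.
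\end{proof}

\subsection{The least singular density}
Until the end of Section \ref{sec:planes}, we suppose that Theorem \ref{thm:bubble} fails for some sequence $\M^i$. A \emph{blow-up} is a limit of $r_j^{-1}(\M^{i_j}-X_j)$ with $i_j\to\infty$, $X_j\to0$ and $r_j\to0$. The set of blow-ups is closed under translations, dilations and limits. Letting $r_j\to0$ slowly gives a static blow-up with $0\in Z$.

Let $\Lambda\geq1$ be the infimum of the densities $\Theta_V(x)$ over all static blow-ups $V$ and all $(x,t)\in Z$. Taking tangent cones and then a limit, we find a static blow-up $V_0$ which is a cone of density $\Lambda$ and has $0\in Z$. Replace $\M^i$ by a sequence of its rescalings which converges to $V_0$. This can only shrink the set of blow-ups. The new set, which we call $\LL$, still contains the cone $V_0$ with $0\in Z$. By the monotonicity formula, every element of $\LL$ has entropy at most $\Lambda$.

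\begin{lemma}\label{lem:list}
A static element of $\LL$ either is a (possibly empty) union of parallel hyperplanes with $\rr\equiv\infty$, or has $Z\neq\emptyset$ and is a cone of density $\Lambda$. In the second case its vertices form an affine subspace $S$, $Z\subset S\times\R$, and up to a rigid motion it is one of the following.
\begin{enumerate}[\upshape(a)]
\item $\CC\times\R^k$ with constant multiplicity, where $k\leq n-3$ and $\CC$ is a non-flat cone with smooth, connected, embedded link.
\item A \emph{book}: a union of half-hyperplanes with common boundary $S$ which is not a hyperplane.
\item A hyperplane of multiplicity $\Lambda$.
\end{enumerate}
In cases \textup{(a)} and \textup{(b)}, $Z=S\times\R$.
\end{lemma}
\begin{proof}
If $Z=\emptyset$ then $V$ is flat, by Lemma \ref{lem:pick} and our supposition. If $(x,t)\in Z$ then $\Theta_V(x)\geq\Lambda$, while the density of $V$ at infinity is at most $\Lambda$. So $V$ is a cone with vertex $x$. It splits off $S$ and is smooth and embedded away from $S$. If $\dim S\le n-2$, the link is connected by Frankel's theorem \cite{Fr}. If $\dim S=n-2$, it would be a great circle, which would enlarge $S$. The last statement holds because $V$ is smooth and embedded outside $Z$.
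\end{proof}

We will exclude (a), (b) and (c) in turn. Since $V_0\in\LL$, this proves Theorem \ref{thm:bubble}. In each case, $\M^i$ will denote a sequence of rescalings which converges to the element of $\LL$ in question. Every limit of $r_i^{-1}(\M^i-X_i)$ with $X_i$ and $r_i$ bounded then belongs to $\LL$. We pass to subsequences without comment.

\section{Cones}\label{sec:cones}

\begin{proposition}\label{prop:cones}
Case \textup{(a)} of Lemma \ref{lem:list} does not occur.
\end{proposition}

Suppose that $\M^i\to q\bC$, where $\bC=\CC\times\R^k$, $\CC\subset\R^{d+1}$ has link $\Gamma$, $d=n-k\geq3$ and $q$ is the multiplicity. We will rescale at the largest scale at which $\M^i$ fails to resemble $q\bC$, and show that the limit is nevertheless $q\bC$. In this section constants may depend on $q\bC$, and we write points as $(x,\z)$ with $x\in\R^{d+1}$ and $\z=(y,t)\in\R^k\times\R$. We set
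\[
r=|x|,\qquad \beta_*=-\tfrac{d-2}{2}\,,\qquad N=n+4\,.
\]
The norm $|\z|$ is parabolic, and the letter $\rho$ is reserved for powers of $2$.

\subsection{Jacobi fields}
A \emph{Jacobi field} is a smooth solution of $\partial_tw=\Delta w+|\II|^2w$ on $(\CC\setminus\{0\})\times\R^k\times\R$. Let $w_j(r,\z)$ be its coefficients in a basis of eigenfunctions of $\Delta_\Gamma+|\II_\Gamma|^2$. Then $v=r^{-\beta_*}w_j$ solves
\begin{equation}\label{eq:bessel}
r^2v_{rr}+rv_r=\kappa_j^2v+r^2(\partial_t-\Delta_y)v\,,
\end{equation}
where $\kappa_j^2\in\R$, $\kappa_j^2\to\infty$ and $\operatorname{Re}\kappa_j\geq0$. We call the numbers $\beta_*+\kappa_j$ with $\kappa_j>0$ \emph{exceptional}. Zero is exceptional because of the translations. The next lemma does not require $\CC$ to be stable.

\begin{lemma}\label{lem:liouville}
Let $w$ be a Jacobi field such that, for some $\beta>\beta_*$ and $M>2|\beta|$,
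\[
\iint_{\Gamma\times\R^{k+1}}w(r\theta,\z)^2(1+|\z|)^{-M}d\theta\,d\z\leq C(r^{2\beta}+r^M)\quad\text{for all } r>0\,.
\]
Then each $w_j$ is a polynomial in $\z$. If $w_j\neq0$, its coefficients of top parabolic degree are multiples of $r^\gamma$ for some exceptional $\gamma$.
\end{lemma}
\begin{proof}
By interior estimates, $rw_r$ satisfies a similar bound. Take the Fourier transform of \eqref{eq:bessel} in $\z$. The operator $\partial_t-\Delta_y$ becomes multiplication by $z=|\xi|^2+i\tau$, and $\operatorname{Re}\sqrt z>0$ where $z\neq0$. On $\{z\ne0\}$, the Wronskians of $\hat v$ with the Bessel functions $K_{\kappa_j}(\sqrt zr)$ and $I_{\kappa_j}(\sqrt zr)$, formed with the derivative $r\partial_r$, are distributions which do not depend on $r$. The first vanishes because $K_{\kappa_j}$ decays exponentially as $r\to\infty$. The second vanishes because, as $r\to0$, $I_{\kappa_j}(\sqrt zr)$ and $r\partial_rI_{\kappa_j}(\sqrt zr)$ stay locally bounded with all their $(\xi,\tau)$-derivatives, while $\hat v$ and $r\hat v_r$ tend to zero. So $\hat v$ is supported at the origin, and its order is bounded. The top coefficients of $v$ solve $r^2c''+rc'=\kappa_j^2c$ and tend to zero as $r\to0$.
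\end{proof}

\subsection{Necks}
Set $U_K(\rho)=\{\rho/K<r<K\rho,\ |\z|<K\rho\}$ and fix a small $\delta>0$. Let $\M$ be a flow or a limit, and let $a:\R^{k+1}\to\R^{d+1}$ be a function, the \emph{centre}. We call the pair $(\z,\rho)$ \emph{conical} if, in $U_{1/\delta}(1)$, $\rho^{-1}(\M-(a(\z),\z))$ has no singular points and consists of $q$ normal graphs $u_1\le\dots\le u_q$ over $\bC$ with $C^3$ norms at most $\delta$. Write $U(\z,\rho)=(a(\z),\z)+U_2(\rho)$.

No translation preserves $\CC$, so $b\cdot\nu$ vanishes on $\CC$ only if $b=0$. Hence:
\begin{equation}\label{eq:T}
\parbox{0.82\textwidth}{translating a $C^2$-small graph over an annulus of $\CC$ by a small $b\in\R^{d+1}$ changes it by approximately $b\cdot\nu$, and so by an amount comparable to $|b|$.}
\end{equation}
We call $\M$ a \emph{neck with radii $\sigma\le R$} (about $\z=0$) if all pairs with $|\z|\leq4R$ and $\sigma\le\rho\le R$ are conical and, for such pairs, $|a(\z)-a(\z')|\le\rho$ whenever $|\z-\z'|\le\rho$. By \eqref{eq:T}, the last bound improves itself to $C\delta\rho$.

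We compare a neck with its translate by $h=(h_y,h_t)\in\R^k\times\R$, $|h|\le R$, modulo translations in $x$. Fix a small $c>0$. If $|b-a(\z+h)+a(\z)|\le c\rho$, then $\M$ and $\M-(b,h)$ are given in $U(\z,\rho)$ by ordered graphs $u_l$ and $u_l'$ over the same translate of $\bC$. Define
\[
W_h(\z,\rho)=\min_b\max_l\sup_{U(\z,\rho)}|u_l'-u_l|\le C\delta\rho\,,
\]
and let $b(\z,\rho)$ be a minimizer. If $|\z-\z'|\le\rho$ and $\rho'\in\{\rho,2\rho\}$ then, by \eqref{eq:T},
\begin{equation}\label{eq:b}
|b(\z,\rho)-b(\z',\rho')|\leq C\big(W_h(\z,\rho)+W_h(\z',\rho')\big).
\end{equation}

\begin{lemma}\label{lem:osc}
Let $\beta\in(\beta_*,1)$ be non-exceptional and let $\delta$ be small, depending on $\beta$. Suppose that a neck with radii $\sigma\le R$ satisfies $W_h(\z,\rho)\le B\rho^s$ for $|\z|\le R$ and $\sigma\le\rho\le R$, where $-n\le s\le0$. Then
\[
W_h(0,\rho)\leq C_\beta\,\rho^\beta\big(\sigma^{1-\beta}+BR^{s-\beta}\big)\quad\text{for}\quad\sigma\le\rho\le R\,.
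\]
\end{lemma}
\begin{proof}
We first prove a strict maximum principle.
\begin{claim}
There is $K$ such that, if $\delta$ is small,
\[
\rho^{-\beta}W_h(\z,\rho)\le\tfrac14\sup\big\{\rho'^{-\beta}W_h(\z',\rho'):|\z'-\z|\le K\rho,\ \rho/K\le\rho'\le K\rho\big\}
\]
whenever all the pairs on the right have $|\z'|\le R$ and $\sigma\le\rho'\le R$.
\end{claim}
\begin{proof}[Proof of the claim]
Otherwise there are counterexamples with $K\to\infty$ and $\delta\to0$. Normalize so that $(\z,\rho)=(0,1)$ and $a(0)=0$, and translate the second flow so that $b(0,1)=0$. Both flows then converge to $q\bC$ away from the axis. With $\e=W_h(0,1)$ we have $W_h(\z',\rho')\le4\e\rho'^\beta$. By \eqref{eq:b}, $b/\e$ is locally bounded. So the functions $(u_l'-u_l)/\e$, formed with $b=0$, converge to Jacobi fields $w^l$. Since $b=0$ was a minimizer, there is no $b_*$ such that $w^l=b_*\cdot\nu$ for all $l$.

On each $(0,\z')+U_2(\rho')$, the $w^l$ are within $4\rho'^\beta$ of a common translation field, and by \eqref{eq:b} the translations belonging to neighbouring regions differ by $C\rho'^\beta$. If $\beta<0$, they converge to some $b_*$ as $\rho'\to\infty$, and $|w^l-b_*\cdot\nu|\le Cr^\beta$. If $\beta>0$, those with $\z'=0$ converge to some $b_*$ as $\rho'\to0$, and $|w^l-b_*\cdot\nu|\le C(r+|\z|)^\beta$. As $\beta<1$, Lemma \ref{lem:liouville} shows in both cases that $w^l-b_*\cdot\nu$ is independent of $\z$. It is therefore bounded by $Cr^\beta$, and it vanishes because $\beta$ is not exceptional. This is a contradiction.
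\end{proof}
Let $M$ be the supremum of $(R-|\z|)^N\rho^{-\beta}W_h(\z,\rho)$ over $\sigma\le\rho\le R-|\z|$. We may assume that $M>0$. Choose a pair at which this quantity exceeds $M/2$. By the claim, either $\rho<K\sigma$ or $R-|\z|\le C\rho$. In the first case $M\le CR^N\sigma^{1-\beta}$, and in the second $M\le CB\rho^{N-\beta+s}\le CBR^{N-\beta+s}$.
\end{proof}

Fix a non-exceptional $\beta_1\in(0,1)$ and set $\gamma=\frac14\min\{\beta_1,1-\beta_1\}$. Then fix non-exceptional numbers $0>\beta_2>\dots>\beta_J=:\beta$ such that
\[
\beta_2>-\gamma,\qquad\beta_{j+1}>\beta_j-1\ \ (j\geq2),\qquad\beta_*<\beta<\beta_*+\tfrac14\,.
\]
We take $\delta$ so small that Lemma \ref{lem:osc} holds for every $\beta_j$, and that the \L ojasiewicz--Simon inequality \cite[Theorem 3]{Si83},
\begin{equation}\label{eq:LS}
\big||\Gamma'|-|\Gamma|\big|\le C\|H_{\Gamma'}\|_{L^2}^{1+2\alpha}\qquad\text{for some }\alpha\in(0,\tfrac12),
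\end{equation}
holds for all hypersurfaces $\Gamma'\subset S^d$ which are $C\delta$-close to $\Gamma$ in $C^3$.

\subsection{The largest non-conical scale}
Let the centre $a(\z)$ of $\M^i$ be a minimum point of $\rr(\cdot,\z)$ on $\{|x|\le1\}$. It tends to zero locally uniformly as $i\to\infty$. Let $m_i$ be the supremum of $\sqrt\rho-|\z|$ over the non-conical pairs with $|\z|\le4$ and $\rho\le1$. Then $m_i>0$, since $\M^i$ is smooth, and $m_i\to0$. Choose a non-conical pair $(\z_i,\sigma_i)$ with $\sqrt{\sigma_i}-|\z_i|\ge m_i/2$. Then $\sigma_i\to0$ and $\z_i\to0$. After moving $(a(\z_i),\z_i)$ to the origin,
\begin{equation}\label{eq:select}
\sqrt\rho\le2\sqrt{\sigma_i}+|\z|\quad\text{for all non-conical pairs with $|\z|\le3$, $\rho\le1$.}
\end{equation}
On the pairs which violate this inequality, the condition on $a$ in the definition of a neck holds by downward induction on $\rho$. So
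\[
\N=\lim\sigma_i^{-1}\M^i\in\LL\,,
\]
equipped with a cluster point of the rescaled centres, is a neck with radii $8$ and $R$ about every point and for every $R$.

\begin{lemma}\label{lem:drift}
For every unit vector $e\in\R^k$, every $\z$ and every $\rho\geq8$, $\N$ satisfies
\begin{equation}\label{eq:slow}
|e\cdot\nu|+\rho|H|\le C\rho^{-\gamma}\quad\text{in}\quad U(\z,\rho)\,.
\end{equation}
(The first term is absent if $k=0$.) Moreover, the links of each sheet of $\N\cap\{\z=0\}$ converge to $\Gamma$ as $r\to\infty$.
\end{lemma}
\begin{proof}
We work on $\M^i$, with $\sigma=\sigma_i$ and $E(\rho)=(\sigma/\rho)^\gamma+\rho^\gamma$. Let $|\z|\le\sqrt\sigma$ and $100\sigma\le\rho\le c$. By \eqref{eq:select}, $\M^i$ is a neck about $\z$ with radii $\sigma'=30(\sigma+\rho^{3/2})$ and $R=\rho^{3/4}$. In any neck, $W_h(\cdot,\rho')\le C|h_y|+C|h_t|/\rho'$, as one sees by taking $b=0$ when $|h|\le\rho'$. Set $\ell=\rho(\sigma'/\rho)^{(1-\beta_1)/2}$ and apply Lemma \ref{lem:osc} with $h=(\ell e,0)$ and with $h=(0,\ell\rho)$. In both cases,
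\[
\frac{W_h(\z,\rho)}{\ell}+\frac\ell\rho\le C\Big(\frac{\sigma'}\rho\Big)^{(1-\beta_1)/2}+C\Big(\frac\rho R\Big)^{\beta_1}\le CE(\rho)\,,
\]
and the minimizers are $O(\ell)$. Taylor's formula now provides vectors $b_e,b_t\in\R^{d+1}$, depending on $(\z,\rho)$, such that
\[
|(e+b_e)\cdot\nu|+\rho|(\vec H+b_t)\cdot\nu|\le CE(\rho)\quad\text{in}\quad U(\z,\rho)\,.
\]
Between neighbouring regions, $b_e$ changes by at most $CE(\rho)$ and $b_t$ by at most $CE(\rho)/\rho$. Summing from the top scale, where $|b_t|\le C$, gives $|b_t|\le CE(\rho)/\rho$. Summing from the scale $\sqrt\sigma$, where $E$ is least, shows that $b_e$ may be taken independent of $(\z,\rho)$. It then tends to zero as $i\to\infty$, because $\M^i\to q\bC$. So, after a rotation which tends to the identity,
\begin{equation}\label{eq:slowi}
|e\cdot\nu|+\rho|H|\le CE(\rho)\quad\text{in}\quad U(\z,\rho)\,.
\end{equation}
This yields \eqref{eq:slow} in the limit.

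Let $\Sigma\subset\R^{d+1}$ be a sheet of $\M^i\cap\{\z=0\}$. For $C\sigma\le2^j\le c$, let $\Gamma_j\subset S^d$ be its link at radius $2^j$, and set $E_j=E(2^j)$, $f=x\cdot\nu_\Sigma/|x|$,
\[
\Theta_j=\int_{\Gamma_j}\sqrt{1-f^2}\quad\text{and}\quad\tau_j^2=\int_{\Sigma\cap\{2^j\le r\le2^{j+1}\}}f^2r^{-d}\,.
\]
By \eqref{eq:slowi} and interior estimates for $e\cdot\nu$, we have $r|H_\Sigma|\le CE_j$ on this annulus. The divergence theorem for $x/|x|^d$ gives $\Theta_{j+1}-\Theta_j=d\,\tau_j^2+O(E_j)$. The mean curvatures of $\Gamma_j$ and $\Gamma_{j+1}$ are bounded by $C(E_j+|f|+r|\nabla f|)$. Since all scaled derivatives of $f$ are bounded, interpolation gives $|f|+r|\nabla f|\le C_\e\tau_j^{1-\e}$ for any $\e>0$. So, by \eqref{eq:LS}, $\Theta_j$ and $\Theta_{j+1}$ are within $C(\tau_j^{1+\alpha}+E_j)$ of $|\Gamma|$. If $C_1$ is large, the numbers $F_j=\Theta_j-|\Gamma|+C_1(2^{\gamma j}-(\sigma2^{-j})^\gamma)$ therefore satisfy
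\[
F_{j+1}-F_j\ge\tau_j^2+E_j\quad\text{and}\quad|F_j|+|F_{j+1}|\le C(F_{j+1}-F_j)^{(1+\alpha)/2}\,.
\]
It follows that $\tau_j\le(F_{j+1}-F_j)^{1/2}\le C\int_{F_j}^{F_{j+1}}|F|^{-1/(1+\alpha)}dF$, and hence that
\[
\sum_{j=j_0}^{j_1}\tau_j\le C(\tau_{j_0}+E_{j_0}+\tau_{j_1}+E_{j_1})^{\alpha/(1+\alpha)}\,.
\]
The left side controls the $L^1$ distance from $\Gamma_{j_0}$ to $\Gamma_{j_1}$. Fix $j_1$ and $2^{j_0}/\sigma$ and let $i\to\infty$, so that $\tau_{j_1}\to0$ and $\Gamma_{j_1}\to\Gamma$. Then let $j_1\to-\infty$. The corresponding quantities on $\N$ thus satisfy
\[
\dist_{L^1}(\Gamma_{j_0},\Gamma)+\sum_{j\geq j_0}\tau_j\le C(\tau_{j_0}+2^{-\gamma j_0})^{\alpha/(1+\alpha)}\,.
\]
So $\tau_j\to0$, and then $\Gamma_j\to\Gamma$.
\end{proof}

\begin{lemma}\label{lem:decay}
In some region $\{r\geq r_0\}$, $\N$ consists of $q$ graphs $u_l$ over $\bC$. They satisfy $u_l=o(r)$ as $r\to\infty$, uniformly in $\z$, and for all $\z$ and $\z'$
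\[
|u_l(x,\z)-u_l(x,\z')|+r|Du_l(x,\z)-Du_l(x,\z')|+r^2|\partial_tu_l|\le Cr^\beta\,.
\]
\end{lemma}
\begin{proof}
Suppose that \eqref{eq:slow} holds with $-\gamma$ replaced by some $s\in[-n,\beta_j)$, as it does when $j=2$. Fix any $h$. Taking $b=0$ and using \eqref{eq:T}, we find $W_h(\z,\rho)+|b(\z,\rho)|\le C|h|\rho^s$ for $\rho\geq|h|$. So Lemma \ref{lem:osc} applies, with $B$ depending on $h$. Letting $R\to\infty$ gives $W_h(\z,\rho)\le C\rho^{\beta_j}$, where $C$ does not depend on $h$. Since $b(\z,\rho)\to0$ as $\rho\to\infty$, summing \eqref{eq:b} gives $|b(\z,\rho)|\le C\rho^{\beta_j}$.

With $\rho=8$, this shows that $a$ is bounded. So the $u_l$ exist, and they oscillate in $\z$ by at most $Cr^{\beta_j}$. By interior estimates for the difference of two solutions, $Du_l$ and $r\partial_tu_l$ oscillate by at most $Cr^{\beta_j-1}$. Each of the derivatives $\partial_{y_p}u_l$ and $\partial_tu_l$ has small mean on long segments in its own direction, so $|D_yu_l|+r|\partial_tu_l|\le Cr^{\beta_j-1}$. Thus \eqref{eq:slow} holds with the exponent $\beta_j-1<\beta_{j+1}$, and we may continue until $j=J$. Finally, $u_l=o(r)$ by Lemma \ref{lem:drift}.
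\end{proof}

By Lemmas \ref{lem:list} and \ref{lem:decay},
\begin{equation}\label{eq:rigid}
\parbox{0.82\textwidth}{any static limit of translates of $\N$ in the $\z$ directions is a translate of $q\bC$,}
\end{equation}
since it is a cone which is asymptotic to $q\bC$.

\begin{lemma}\label{lem:flux}
After translating $\N$ in the $x$ directions, $|u_l|\le Cr^\beta$ for large $r$.
\end{lemma}
\begin{proof}
Apply \eqref{eq:energy} to $\psi(r/R)\,\xi(y/L,t/L^2)$, where $\psi$ and $\xi$ are standard cut-off functions, $R\geq2r_0$ is fixed and $L\to\infty$. The terms in which $\xi$ is differentiated are $O(L^{k+1})$. What remains has the form
\[
\sum_l\int\!\!\int_{\bC}\xi\,\partial_tu_l\,G(x,u_l,Du_l)\,dt\,,
\]
where $RG$ is a fixed smooth function of $(x/R,u_l/R,Du_l)$ supported where $r$ is comparable to $R$. If we freeze $G$ at $\z=0$, integration by parts in $t$ shows that the integral is $O(L^k)$. By Lemma \ref{lem:decay}, the error made in doing so is at most $CL^{k+2}R^{d}R^{\beta-2}R^{-1}R^{\beta-1}\le CL^{k+2}R^{-3/2}$. Hence
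\[
\limsup_{L\to\infty}L^{-k-2}\omega(\{r\le R,\ |\z|\le L\})\le CR^{-3/2}\,.
\]
The left side is non-decreasing in $R$, so it vanishes. Consequently, some limit of translates of $\N$ in the $\z$ directions is static. Now use \eqref{eq:rigid} and Lemma \ref{lem:decay}.
\end{proof}

\begin{lemma}\label{lem:Nstatic}
$\N$ is static.
\end{lemma}
\begin{proof}
Position $\N$ as in Lemma \ref{lem:flux}. Let $\mathsf e(\z,\rho)$ be the largest of the $C^2$ norms of the $q$ graphs over $\bC$ which make up $\rho^{-1}(\N-(0,\z))$ in $U_2(1)$, if there are such graphs, free of singular points, and this number is less than $\delta$. Otherwise set $\mathsf e(\z,\rho)=\delta$. Then $\mathsf e\le C\rho^{\beta-1}$. Choose $\e>0$ such that $[\beta-\e,\beta+\e]\subset(\beta_*,0)$ contains no exceptional number. Set $p_s(\z)=s^{-k-2}(1+|\z|/s)^{-N}$ and
\[
\mathcal A(\z,\rho)=\sum_{\rho'}\min\Big\{\frac{\rho}{\rho'},\frac{\rho'}{\rho}\Big\}^{2\e}\Big(\frac{\rho'}\rho\Big)^{2-2\beta}\!\int \mathsf e(\z',\rho')^2p_{\max\{\rho,\rho'\}}(\z-\z')\,d\z'.
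\]
\begin{claim}
For each $\theta>0$ there is $K$ such that $\mathsf e(\z,\rho)^2\le\theta\mathcal A(\z,\rho)$, unless $\rho\le K$ and $\omega(P((0,\z),K\rho))\geq\rho^n/K$.
\end{claim}
\begin{proof}[Proof of the claim]
Take counterexamples with $K\to\infty$ and rescale each pair to $(0,1)$. Note that a small bound for the mean of $\mathsf e(\cdot,\rho')^2$ over a cylinder of radius $\rho'$ gives a pointwise bound for the graphs there. The rescalings converge to $q\bC$, smoothly away from the axis. This is clear if $\rho\to\infty$. Otherwise the limit is a static element of $\LL$. The bound $\mathcal A\le\delta^2/\theta$ shows that, for each $L$ and all large $\rho'$, it lies within $C_L\rho'^{\beta+\e}$ of $q\bC$ in $U_L(\rho')$. By Lemma \ref{lem:list} it is a cone, and since $\beta+\e<0$ it equals $q\bC$.

So $\mathsf e(0,1)\to0$, and the graphs divided by $\mathsf e(0,1)$ converge to Jacobi fields $w$, not all zero, which satisfy
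\[
\iint w(r\theta',\z)^2p_{\max\{1,r\}}(\z)\,d\theta' d\z\le Cr^{2\beta}\max\{r,1/r\}^{2\e}\,.
\]
By Lemma \ref{lem:liouville}, there is an exceptional $\gamma'$ with $r^{\gamma'}\le Cr^\beta\max\{r,1/r\}^\e$ for all $r$. This contradicts the choice of $\e$.
\end{proof}

For $R\ge1$ define $\phi_R=R^{-k-2}\big(1+R^{-4}((r^2+|y|^2)^2+t^2)\big)^{-N/4}$ and
\[
I(R)=\sup_{s\ge R}\int\phi_s\,d\omega,\qquad S(R)=\sup_{\rho}\sup_{s\geq\max\{\rho,R\}}\rho^{2-2\beta}\int\mathsf e(\z,\rho)^2p_s(\z)\,d\z\,.
\]
The bound for $\mathsf e$ shows that $S(R)$ is finite. By the claim,
\[
\mathsf e(\z,\rho)^2\le\theta\mathcal A(\z,\rho)+1_{\{\rho\le K\}}K\rho^{-n}\omega(P((0,\z),K\rho))\,.
\]
Multiply by $\rho^{2-2\beta}p_s$ and integrate. Since $p_s*p_{s'}\le Cp_{\max\{s,s'\}}$ and $4-2\beta-d>0$, we obtain $S(R)\le C\theta S(R)+C_KI(R)$. Fixing a small $\theta$ gives
\begin{equation}\label{eq:SI}
S(R)\le CI(R)\quad\text{for all}\quad R\geq1\,.
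\end{equation}

On the other hand, let $\mu_0$ be the measure $\mu$ of the static flow $q\bC$. Since $\int\partial_t\phi_R\,d\mu_0=0$, \eqref{eq:energy} gives
\[
\int\phi_R\,d\omega\le2\int\partial_t\phi_R\,d(\mu-\mu_0)+\int\frac{(D\phi_R\cdot\nu)^2}{\phi_R}\,d\mu\,.
\]
The axis has $\mu$-measure zero. Decompose the right side by a partition of unity which is dyadic in $r$ and continuous in $\z$, with pieces depending only on $(r,\z)$ and supported well inside the sets $(0,\z)+U_2(\rho)$. On a small graph over $\bC$, the area element and the distance to the axis change only to second order, and $|D\phi_R\cdot\nu|\le C\mathsf e|D\phi_R|$. So a piece contributes at most $CR^{-2}\rho^{n+2}\mathsf e(\z,\rho)^2\sup\phi_R$, per volume $\rho^{k+2}$ in $\z$. The same bound is trivial when $\mathsf e=\delta$. On such a piece, $\phi_R\le C\min\{1,R/\rho\}^{N-k-2}p_{\max\{\rho,R\}}(\z)$. Since $0<d-2+2\beta<\frac12$,
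\[
\int\phi_R\,d\omega\le CR^{-2}S(R)\sum_\rho\rho^{d-2+2\beta}\min\{1,R/\rho\}^{N-k-2}\le CR^{-3/2}S(R)\,.
\]
As $S$ is non-increasing, $I(R)\le CR^{-3/2}S(R)$. With \eqref{eq:SI}, this shows that $I(R)=0$ for large $R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cones}]
Return $\N$ to its original position. By Lemma \ref{lem:Nstatic} and \eqref{eq:rigid}, it is a translate of $q\bC$, so $\rr(\cdot,0)$ vanishes somewhere. The origin was chosen to minimize $\rr(\cdot,0)$, so it lies on the axis and $\N=q\bC$. But then $(0,\sigma_i)$ is conical for large $i$, contrary to its choice.
\end{proof}

\section{Sheets and books}\label{sec:sheets}

We now use embeddedness to split a nearly flat flow into sheets, away from a set on which we have no control. Let $X\in\M$. We say that $\M$ is \emph{$\eta$-flat at $(X,r)$ with normal $e$} if the slices $\Sigma'_t$ of $r^{-1}(\M-X)$ have the following properties for $|t|\le100$: the set $\Sigma'_t\cap B_{10}$ lies within $\eta$ of $e^\perp$, the set $e^\perp\cap B_{10}$ lies within $\eta$ of $\Sigma'_t$, and the area ratio of $\Sigma'_t$ in $B_1$ is within $\eta$ of $\Lambda$. We fix a small $\eta=\eta(n,\lambda,\Lambda)$ and write \emph{flat} for $\eta$-flat. If $\M$ is flat at $(X,r)$ and $\rr(X)\geq20r$, then $\M\cap P(X,5r)$ consists of exactly $\Lambda$ graphs of small slope over $e^\perp$. Normals at nearby points and comparable scales agree, up to sign, to within $C\eta$.

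Suppose that $m=\Lambda$ is an integer and that $\M$ is flat at $(X,1)$ with normal $e_{n+1}$ for all $X\in\M\cap P_1$. For such $X$, let $r(X)$ be the largest dyadic $r\le1$ with $20r\le\rr(X)$. Call $X$ \emph{good} if $\M$ is flat at $(X,r)$ for all dyadic $r\in[r(X),1]$, and \emph{bad} otherwise.

If $X$ is good, orient the normals successively, starting from $e_{n+1}$, so that each is close to the previous one. The last of them orders the $m$ graphs in $P(X,5r(X))$. The \emph{label} of $X$ is the number of the graph on which it lies. Let $X'$ be another good point with $|X'-X|\le2r(X)$. Then $r(X')/r(X)\in\{\frac12,1,2\}$ and, by induction on the scale, the oriented normals at $X$ and $X'$ are close. So the label of $X'$ is also its number among the graphs at $X$. In particular, labels are locally constant.

If $X$ is bad, let $\sigma(X)\in[r(X),\frac12]$ be the largest dyadic scale below $1$ at which flatness fails. Then $\rr(X)<40\sigma(X)$. Given $K\geq2$, Vitali's lemma provides finitely many bad points $X_a$ such that, with $s_a=K\sigma(X_a)$, the cylinders $P(X_a,s_a)$ are disjoint and each $P(X,K\sigma(X))$ lies in some $P(X_a,5s_a)$. Let $\chi$ be the product of standard cut-off functions which vanish on $P(X_a,6s_a)$ and equal one outside $P(X_a,7s_a)$. The cylinders of any one size have bounded overlap, so
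\begin{equation}\label{eq:g}
|\partial_t\chi|+|D^2\chi|+|D\chi|^2\le Cg,\qquad g:=\sum_as_a^{-2}1_{P(X_a,7s_a)}\,.
\end{equation}
Let $\chi_j$ equal $\chi$ at points with label $j$ and zero elsewhere. These functions are smooth on $\M\cap P_1$, and $\chi=\sum_j\chi_j$ there.

\begin{proposition}\label{prop:books}
Case \textup{(b)} of Lemma \ref{lem:list} does not occur.
\end{proposition}
\begin{proof}
Suppose that $\M^i$ converges to a book with $0\in S$. Choose $X_i\in\M^i$ with $X_i\to0$, and choose $\eta'\ll\eta$ such that $\M^i$ is not $\eta'$-flat at $(X_i,1)$. Call $(X,r)$ a \emph{candidate} if $X\in\M^i$, $\rr(X)\le40r$ and $\M^i$ is not $\eta'$-flat at $(X,r)$. Let $R_i\to\infty$ so slowly that $\omega(P_{R_i})\to0$, and set
\[
\mathcal D(X,r)=r^{-n}\int_{P_{R_i}}\big(1+|Y-X|/r\big)^{-n-4}d\omega(Y)\,.
\]
Start from $(X_i,1)$. As long as possible, replace the current candidate $(X,r)$ by a candidate $(X',r')$ with $r'\le r/2$, $|X'-X|\le100r$ and $\mathcal D(X',r')\le\mathcal D(X,r)$. The process stops because $\M^i$ is smooth. Rescale the last candidate to $(0,1)$.

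Since $\mathcal D(0,1)\to0$, the new limit is static. It has $\rr(0)\le40$ and is not a hyperplane of multiplicity $\Lambda$. By Lemma \ref{lem:list} and Proposition \ref{prop:cones} it is a book, on which $\rr=\dist(\cdot,S)$. If $s\le\frac12$ and the points $Y_a\in P_{100}$ are $s$-separated, then $\sum_a\mathcal D(Y_a,s)\le Cs^{-n}\mathcal D(0,1)$. Each candidate $(Y_a,s)$ has $\mathcal D(Y_a,s)>\mathcal D(0,1)$, so
\begin{equation}\label{eq:count}
\text{at most $Cs^{-n}$ of the pairs $(Y_a,s)$ are candidates.}
\end{equation}

Move the nearest point of $S$ to the origin. The set $(S\times\R)\cap P_1$ contains $cs^{-n-1}$ points which are $2s$-separated, and each is a limit of points of $\M^i$ at which $\rr\to0$. If $s$ is small, \eqref{eq:count} shows that $\M^i$ is $\eta'$-flat at scale $s$ at one of these points. So, after a rotation, the book lies in $\{|x_{n+1}|\le C\eta'\dist(x,S)\}$. By stationarity it has the same number $m=\Lambda$ of pages, counted with multiplicity, on either side of $S$.

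Consequently, given $\e>0$ and for large $i$, $\M^i$ is flat with normal $e_{n+1}$ at all $(X,r)$ with $X\in\M^i\cap P_1$ and $\max\{\e,r(X)\}\le r\le1$. So the construction above applies, with $K=2$, and $\max s_a\to0$. The pairs $(X_a,\sigma(X_a))$ are candidates. Summing \eqref{eq:count} over dyadic scales gives
\[
\int\sqrt g\,d\mu\le C\sum_as_a^{n+1}\le C\max_as_a\to0\,.
\]
Away from $S$, the labels are eventually given by height. So $\chi_j\mu$ converges in $P_1$ to the union of the $j$th pages on the two sides. Its first variation, integrated in time, is bounded by $C\int_{P_1}(\sqrt g+|H|)\,d\mu\to0$. Hence each such pair of pages is a hyperplane containing $S$. These hyperplanes are ordered, so they coincide, and the limit is not a book after all.
\end{proof}

\section{Hyperplanes}\label{sec:planes}

\begin{proposition}\label{prop:planes}
Case \textup{(c)} of Lemma \ref{lem:list} does not occur.
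\end{proposition}

Suppose that $\M^i$ converges to $e_{n+1}^\perp$ with multiplicity $m=\Lambda$ and $0\in Z$. We now know that every static element of $\LL$ with $\rr\not\equiv\infty$ is a hyperplane of multiplicity $m$. It follows that there is $K\geq2$ such that, for large $i$, all bad points satisfy $\omega(P(X,K\sigma(X)))\geq\sigma(X)^n/K$. Indeed, otherwise rescaling at $(X,\sigma(X))$ would give such a hyperplane in the limit, although flatness fails there. We use this $K$ in the construction of Section \ref{sec:sheets}. Then $\max s_a\to0$ and
\begin{equation}\label{eq:cost}
s_a^n\le C\omega(P(X_a,s_a))\,.
\end{equation}

By point picking, there are $X_i\in\M^i$ with $X_i\to0$ and $\rho_i:=|\II(X_i)|^{-1}\to0$ such that $\rho_i^{-1}(\M^i-X_i)$ converges smoothly to a non-flat limit. This limit is not static, so $\omega(P(X_i,L\rho_i))\geq c\rho_i^n$ for some fixed $L\ge1$ and $c>0$. Move $X_i$ to the origin and set
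\[
Q(r)=r^{-n}\omega(P_r)+r^{-n-4}\sum_{j=1}^m\min_w\int_{P_r}\chi_jw^2d\mu\,,
\]
where $w$ ranges over the affine functions of $x$ with $|Dw|=1$. Then $Q(r)\to0$ for each fixed $r\le\frac12$.

Let $\theta\le\frac1{64}$ be a dyadic constant, to be chosen later. The constants $C$ below do not depend on $\theta$. Choose $\e=\e_i\to0$ so slowly that the largest radius $r=\theta^l/2$, $l\geq0$, with $Q(r)>\e$ tends to zero. This radius exists and is at least $L\rho_i$. Rescale so that it becomes $\theta$, carrying along the labels and the functions $\chi_j$, and let $R_i\to\infty$ be the image of the radius $\frac12$. Then $\rr(0)\le1$ and
\begin{equation}\label{eq:Qtheta}
Q(\theta)>\e\geq Q(1),\qquad\omega(P_R)\le\theta^{-n}\e R^n\quad\text{for }1\le R\le R_i\,.
\end{equation}
So the new limit is again a hyperplane of multiplicity $m$, which we rotate to $e_{n+1}^\perp$. Since $\max s_a=o(R_i)$, \eqref{eq:cost} and \eqref{eq:Qtheta} show that the cylinders $P(X_a,7s_a)$ which meet $P_1$ have radii tending to zero. Using \eqref{eq:cost} again, and summing only over the cylinders which meet $P_{3/4}$, we get
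\begin{equation}\label{eq:small}
\int_{P_{3/4}}g\,d\mu\le C\e,\qquad\int_{P_{3/4}}\sqrt g\,d\mu+\sum_as_a^{n+2}=o(\e)\,.
\end{equation}
We will show that $Q(\theta)\le C\theta^2\e$. The first step is to see that each sheet covers the hyperplane once. Let $\vartheta\in[0,\frac\pi2]$ be the angle between $\R\nu$ and $\R e_{n+1}$.

\begin{lemma}\label{lem:fibre}
Let $e=e^i\to e_{n+1}$, let $\pi$ be the projection onto $e^\perp\times\R$, and let $N_j(Y)$ be the sum of $\chi_j$ over $\M^i\cap P_1\cap\pi^{-1}(Y)$. For each fixed $r\le\frac13$,
\[
\int_{(e^\perp\times\R)\cap P_r}|N_j-1|\le C\mu\big(P_{2r}\cap\{\vartheta\geq\tfrac1{10}\}\big)+o(\e)\,.
\]
\end{lemma}
\begin{proof}
Let $X\in\M^i\cap P_{3r/2}$ and let $\rho\le1$ be dyadic. Call $(X,\rho)$ \emph{steep} if $\M^i$ is flat there with a normal at an angle of at least $\frac15$ from $\R e_{n+1}$. Steep pairs have $\rho=o(1)$. Applying \eqref{eq:Q} to the square of the height above the approximating hyperplane shows that $\mu(P(X,\rho)\cap\{\vartheta\geq\frac1{10}\})\geq c\rho^{n+2}$ for a steep pair. Let $E$ be the union of the cylinders $P(X,10\rho)$ over the steep pairs and of the $P(X_a,7s_a)$ which meet $P_{3r/2}$. By Vitali's lemma and \eqref{eq:small}, $\mu(E)+|\pi E|$ is bounded by the right side of the desired estimate. We consider the fibres of $\pi$ over $P_r$, within $P_1$.

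Suppose that a fibre contains a point $X\in\M^i\setminus E$. Then $X$ is good and none of its scales is steep. By flatness at these scales, every point of $\M^i$ on the fibre lies within $2r(X)$ of $X$. So there are exactly $m$ such points, one on each graph at $X$. If the fibre misses $E$, they carry the labels $1,\dots,m$, and $N_j=1$.

Next, suppose that a fibre $F$ at time $t$ misses $\M^i$. Let $X=(x,t)$ be a nearest point of $\Sigma^i_t$, at distance $\ell=o(1)$, and let $\rho$ be the least dyadic number with $\rho\geq\max\{\ell,r(X)\}$. If $\M^i$ is not flat at $(X,\rho)$ then $X$ is bad with $\sigma(X)\geq\ell$, so $F$ meets $E$. The same is true if $(X,\rho)$ is steep. The remaining case is impossible: if $\rho=r(X)$ then the graphs at $X$ cross $F$, and otherwise $\Sigma^i_t$ comes within $\eta\rho<\ell$ of $F$.

So $N_j=1$ outside $\pi E$, and $\int|N_j-1|\le(m+1)|\pi E|+\mu(E)$.
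\end{proof}

In particular, $\chi_j\mu$ converges in $P_{1/4}$ to Lebesgue measure on $e_{n+1}^\perp\times\R$.

\begin{lemma}\label{lem:height}
There are affine functions $w_j$ with unit gradients $\nu_j\to e_{n+1}$ such that, for large $i$,
\[
\int_{P_{8\theta}}\chi_jw_j^2\,d\mu+\theta^2\int_{P_{4\theta}}\chi_j|\nabla w_j|^2d\mu\le C\theta^{n+6}\e\,.
\]
\end{lemma}
\begin{proof}
Fix $j$ and let $w$ be the corresponding minimizer in $Q(1)$. Up to sign, $w\to x_{n+1}$, so $w\to0$ uniformly on $\M^i\cap P_1$. Any affine function $\tilde w$ with unit gradient satisfies $\square\tilde w=0$, and so
\begin{equation}\label{eq:sub}
\square(\chi_j\tilde w^2)\le-2\chi_j|\nabla\tilde w|^2+C(\tilde w^2g+|\tilde w|\sqrt g)\,.
\end{equation}
If $\tilde w\to0$ uniformly on $\M^i\cap P_1$, the integral of the last term over $P_{3/4}$ is $o(\e)$, by \eqref{eq:small}.

Set $f=w/\sqrt\e$. In $P_{1/4}$, the measures $\chi_jf\mu$ converge weakly to a function $v$ on $e_{n+1}^\perp\times\R$ with $\|v\|_{L^2}\le1$. The integrals of $|\square(\chi_jf)|$, $\chi_j|fH|$ and $|f|H^2$ over $P_{1/4}$ tend to zero. So, by \eqref{eq:parts}, $v$ solves the heat equation.

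We claim that the convergence is strong. Let $\xi$ be a cut-off function which is radial in $x$, supported in $P_{1/16}$ and equal to one near the origin. For $X\in\M^i\cap P_{1/8}$ set $\psi_X=\xi^2(\cdot-X)\Phi_X$. Accounting for the pole of $\Phi_X$ in \eqref{eq:Q}, we obtain for $u\geq0$
\[
u(X)\le\int u\,\mathcal Q\psi_X\,d\mu+\int\psi_X(\square u)_+\,d\mu\,.
\]
Here $\mathcal Q\psi_X(Y)$ is a fixed continuous function of $Y-X$ and $\nu$, with compact support. On a horizontal hyperplane it equals $(\partial_t+\Delta)\psi_X$, so it reproduces the value at $X$ of any solution of the heat equation. Take $u=\chi_j(f-c)^2$ with $c\in\R$. This gives
\[
\chi_j(f-c)^2\le C-2cv+c^2+U_c\quad\text{on}\quad\M^i\cap P_{1/8}\,,
\]
where $C$ does not depend on $c$, and $U_c\to0$ in $L^1(\mu)$ by \eqref{eq:sub} and the entropy bound. The case $c=0$ shows that $\chi_jf^2$ is uniformly integrable. The cases $c=\pm M$ show that $2M|f-v|\le C+|U_M|+|U_{-M}|$ where $\chi_j=1$. Since $M$ is arbitrary and $\mu(P_{1/8}\cap\{0<\chi_j<1\})\to0$, we conclude that $\int_{P_{1/8}}\chi_j(f-v)^2d\mu\to0$.

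On $P_{8\theta}$, $v$ is within $C\theta^2$ of an affine function $v_0$ of $x$. Let $w_j$ be $w-\sqrt\e\,v_0$, normalized to have unit gradient. The bound for the first integral follows. The bound for the second follows from it by \eqref{eq:Q} and \eqref{eq:sub}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:planes}]
Set $T=\sum_j\int_{P_{4\theta}}\chi_j|\nabla w_j|^2d\mu$, and note that $|\nabla w_j|^2=1-(\nu\cdot\nu_j)^2$. Let $\pi_j$ be the projection along $\nu_j$. Set $\phi_j=\xi^2\circ\pi_j$, where $\xi$ is now a cut-off function which equals one on $P_\theta$ and is supported in $P_{2\theta}$. We apply \eqref{eq:energy} on $\M^i\cap P_1$ to
\[
\Psi=\sum_j\chi_j\phi_j+(1-\chi)\phi_1\,,
\]
which equals one in $P_\theta$. We have
\[
\frac{d\Psi}{dt}=\sum_j\chi_j\frac{d\phi_j}{dt}+(1-\chi)\frac{d\phi_1}{dt}+\sum_j(\phi_j-\phi_1)\frac{d\chi_j}{dt}\,.
\]
Since $\phi_j-\phi_1\to0$ uniformly and $\omega(P_1)\le\e$, the last two terms have integral $o(\e)$, by \eqref{eq:g} and \eqref{eq:small}. Since $D\phi_j\perp\nu_j$,
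\[
D\phi_j\cdot\vec H\le\tfrac12\phi_jH^2+C\theta^{-2}|\nabla w_j|^2\,.
\]
The function $\partial_t\phi_j$ has integral zero on $\nu_j^\perp\times\R$, so the area formula gives
\[
\int\chi_j|\nu\cdot\nu_j|\,\partial_t\phi_j\,d\mu=\int_{\nu_j^\perp\times\R}(N_j-1)\partial_t\phi_j\le C\theta^{-2}T+o(\e)\,,
\]
by Lemma \ref{lem:fibre} with $r=2\theta$. Removing the factor $|\nu\cdot\nu_j|$ costs at most $C\theta^{-2}T$. Altogether, $\omega(P_\theta)\le C\theta^{-2}T+o(\e)$. With Lemma \ref{lem:height}, this gives $Q(\theta)\le C\theta^2\e$ for large $i$, which contradicts \eqref{eq:Qtheta} when $\theta$ is small.
\end{proof}

This completes the proof of Theorem \ref{thm:bubble}. We will use it in the following form.

\begin{corollary}\label{cor:bubble}
Let $X$ be a singular point of a limit of flows $\M^i$, and suppose that $\omega\le C\mu$ near $X$. Then there are $X_i\to X$ and $r_i\to0$ such that a subsequence of $r_i^{-1}(\M^i-X_i)$ converges smoothly to a non-flat minimal hypersurface of bounded curvature.
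\end{corollary}
\begin{proof}
We have $r^{-n}\omega(P(X,r))\le Cr^2$. So Theorem \ref{thm:bubble} applies to $s_i^{-1}(\M^i-X)$ if $s_i\to0$ slowly.
\end{proof}

\section{Singularities}\label{sec:singularities}

\begin{proof}[Proof of Theorem \ref{thm:singular}]
Suppose that (2) fails, and let $r_i\to0$. By the monotonicity formula, $\int|\vec H-x^\perp/2t|^2d\mu\to0$ on compact subsets of $\{t<0\}$ along the flows $r_i^{-1}(\M-X_0)$. So any limit satisfies $\omega\le C\mu$ locally in $\{t<0\}$. By Corollary \ref{cor:bubble} it has no singular points there, and hence it is a smooth, embedded shrinker with multiplicity. It is not empty, since the flow reaches $X_0$.

To show that the multiplicity is one, consider $\tilde\Sigma_\tau=\mathrm e^{\tau/2}(\Sigma_{T-\mathrm e^{-\tau}}-x_0)$. Set $R=\sqrt{2n}+2$. Let $d(\tau)$ be the infimum of $1$ and of the distances $|p-p'|$, where $p\in\tilde\Sigma_\tau\cap\overline B_R$ and $p'\neq p$ is a point of $\tilde\Sigma_\tau$ on the normal line at $p$. It is bounded away from zero on bounded intervals. By comparison with spheres, every component of a shrinker meets $\overline B_{\sqrt{2n}}$. So if some limit has higher multiplicity, there are $\tau_i\to\infty$ such that $d(\tau_i)\to0$ and $d(\tau_i)\le2d(\tau)$ for all $\tau\le\tau_i$.

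A subsequence of $\tilde\Sigma_{\tau_i+\tau}$ converges smoothly to a shrinker. A pair of points which nearly realizes $d(\tau_i)$ lies on two different sheets over one component $\Sigma$. These sheets are graphs over any compact part of $\Sigma$, because they are ordered. Let $u_i>0$ be their difference divided by $d(\tau_i)$. It solves a linear parabolic equation and is bounded at one point of $\Sigma\cap B_{R+1}$ at time zero. By the parabolic Harnack inequality, $u_i$ subconverges on $\Sigma\times(-\infty,0)$ to a solution of
\[
\partial_\tau u=Lu:=\Delta u-\tfrac12x\cdot\nabla u+(|\II|^2+\tfrac12)u\,,
\]
with $u\geq0$ everywhere and $u\geq\frac13$ on $\Sigma\cap B_{R-1}$. Testing with a cut-off function shows that, on a large compact domain of $\Sigma$, the first Dirichlet eigenfunction $\varphi>0$ satisfies $L\varphi\geq\varphi/4$. So $J(\tau)=\int u\varphi\,\mathrm e^{-|x|^2/4}$ satisfies $J'\geq J/4$, and $J(\tau)\to0$ as $\tau\to-\infty$. This contradicts the lower bound for $u$.

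Finally, if some limit were a hyperplane of multiplicity one, then $X_0$ would be a regular point, by White's local regularity theorem \cite{Wh05}.
\end{proof}

\section{Translators}\label{sec:translators}

It remains to treat ancient solutions whose blow-down is a hyperplane. Their curvature has to travel into a region which is almost flat, and we will find a translator at its leading edge.

\begin{proposition}\label{prop:front}
Let $\M^i$ be flows on $(-\infty,T_i)$, $T_i>0$, which converge smoothly in $\{t<0\}$ to $e_{n+1}^\perp$ with some multiplicity. Suppose that $0\in\M^i$ and $|\II(0)|\to\infty$. Then some sequence of translates and dilates of the $\M^i$ converges smoothly to a non-flat translator or minimal hypersurface of bounded curvature.
\end{proposition}

Write $x=(y,x_{n+1})$ and let $\vartheta$ be the angle between $\R\nu$ and $\R e_{n+1}$. Since $\square\nu=|\II|^2\nu$,
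\[
\square\vartheta=-\cot\vartheta\,(|\II|^2-|\nabla\vartheta|^2)\le0\quad\text{where}\quad0<\vartheta<\tfrac\pi2\,.
\]
If $\vartheta\le\frac\pi4$ in $B_r(x)\times[t-r^2,t]$, then the interior estimate of Ecker and Huisken \cite{EH}, followed by linear estimates for the components of $\nu$, gives
\begin{equation}\label{eq:EH}
|\II(x,t)|\le Cr^{-1}\sup\vartheta\,.
\end{equation}

\begin{lemma}\label{lem:edge}
After translations, dilations and rotations fixing $e_{n+1}$, the time intervals of the $\M^i$ exhaust $\R$, $0\in\M^i$, $\vartheta(0)\geq\frac\pi4$ and
\begin{equation}\label{eq:tail}
\vartheta+|\II|\le C\mathrm e^{-\frac45(x_1-t)}+o(1)\quad\text{on compact subsets of }\{x_1-t\geq2\}\,.
\end{equation}
\end{lemma}
\begin{proof}
By comparison with spheres, $x_{n+1}\to0$ on bounded subsets of $\M^i\cap\{t\le0\}$. By \eqref{eq:EH}, there are points $(y^*,x_{n+1}^*,t^*)\to0$ of $\M^i$ with $t^*\le0$ and $\vartheta\geq\frac\pi4$. Let $X_i$ minimize $t+|y-y^*|^4$ among the points of $\M^i$ at which $\vartheta\geq\frac\pi4$, $|y|\le2$, $|x_{n+1}|\le1$ and $-1\le t\le0$. The minimum $\bar t\le0$ tends to zero, by the smooth convergence for $t<0$. Move $(y^*,0,\bar t)$ to the origin. Then $\vartheta<\frac\pi4$ in
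\[
\Omega=\{|y|^4<-t\le\tfrac12,\ |x_{n+1}|\le1\}\,,
\]
and $|y|^4=-t$ at $X_i$.

With $\tau=-t$, the function $W=\exp\big((|y|^2-\tau^{1/2})/10\tau\big)$ satisfies
\[
\square W\geq\frac{W}{10\tau^2}\Big(\frac35|y|^2-\frac12\tau^{1/2}-2n\tau\Big).
\]
For small $\tau$, this is positive where $|y|^2\geq\frac9{10}\tau^{1/2}$. Elsewhere, $W\le\exp(-\tau^{-1/2}/100)$. So $\square(W+t)\geq0$ for small $\tau$, and $W=1$ on the lateral boundary of $\Omega$. We apply the maximum principle from a time which tends to zero so slowly that $\vartheta=o(1)$ in $\Omega$ until then. It yields
\[
\vartheta\le W+o(1)\quad\text{on}\quad\M^i\cap\Omega\,.
\]

Let $-\tau_i$ be the time of $X_i$. If $\tau_i=0$, the trajectory through $X_i$ would have $|y|=O(\tau)$. It would lie in $\Omega$ for small $\tau>0$, with $W\to0$, and we would get $\vartheta(X_i)=o(1)$. So $0<\tau_i\to0$. Rotate so that the $y$-component of $X_i$ is $-\tau_i^{1/4}e_1$. Then move $X_i$ to the origin and dilate by $c_i=\frac14\tau_i^{-3/4}$, the speed of $\partial\Omega$ at $X_i$. Since $c_i\tau_i^{1/4}\to\infty$ and $c_i^2\tau_i\to\infty$, $\Omega$ converges to $\{x_1>t\}$ and $W$ converges to $\mathrm e^{-\frac45(x_1-t)}$. Now use \eqref{eq:EH}.
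\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:front}]
Normalize the flows as in Lemma \ref{lem:edge}. Given $F\in C_c^\infty(\R^{n+1}\times\R)$, apply \eqref{eq:energy} to $\partial_1F$ and the first variation formula to the vector field $\partial_tF\,e_1$. The two terms $\int\partial_1\partial_tF\,d\mu$ cancel, which leaves
\begin{equation}\label{eq:identity}
\int\big(\partial_1F\,H^2-D\partial_1F\cdot\vec H+\partial_tF\,e_1\cdot\vec H-D\partial_tF\cdot e_1^\perp\big)d\mu=0\,.
\end{equation}
Set $E=\mathrm e^{x_1-t}$, $h=e_1\cdot\nu$ and $\mathfrak d=E|\vec H-e_1^\perp|^2\mu$. We will use test functions
\[
\phi=\phi_L\xi^4,\qquad\phi_L=\exp\big(-L^{-1}\sqrt{L^2+|y|^2+t^2}\big)\,,\qquad L\geq1,
\]
and we first take $F=E\phi$ for a general $\phi\geq0$. The terms of \eqref{eq:identity} without derivatives of $\phi$ add up to $\int\phi\,d\mathfrak d$. Let $[\phi]$ be the sum of the absolute values of all spacetime derivatives of $\phi$ of orders one and two, and set $[\phi]^\perp=|D\phi\cdot\nu|+|D\partial_1\phi\cdot\nu|+|D\partial_t\phi\cdot\nu|$. Then
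\begin{equation}\label{eq:I0}
\int\phi\,d\mathfrak d\le C\int E\big([\phi](H^2+h^2)+[\phi]^\perp(|H|+|h|)\big)d\mu\,.
\end{equation}

We must keep $[\phi]^\perp$ small where the flow is horizontal. Pass to a limit. In $\{x_1-t\geq3\}$ it consists of finitely many smooth sheets, and by \eqref{eq:tail} each converges exponentially to a fixed height as $x_1-t\to\infty$. So $|x_{n+1}|\le A$ there, for some $A$. The function $(|x_{n+1}|-A)_+^2$ is a subsolution of $\square$, and its integral against $\Phi_X$ tends to zero as $t\to-\infty$, because it vanishes on $\{x_1\geq t+3\}$. By the weighted monotonicity formula, the whole limit lies in the slab $\{|x_{n+1}|\le A\}$. We may therefore use test functions which do not depend on $x_{n+1}$ near this slab. For these, $[\phi]^\perp\le C[\phi]\sin\vartheta$, and also $|h|\le\sin\vartheta$. With $\mathfrak t=E\sin^2\vartheta\,\mu$, \eqref{eq:I0} becomes
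\begin{equation}\label{eq:I}
\int\phi\,d\mathfrak d\le C\int[\phi]\,d(\mathfrak d+\mathfrak t)\,.
\end{equation}

Next we show that $\mathfrak t$ is controlled by the region where the curvature is not small. For $p\le n$, set $u=E\nu_p^2$, where $\nu_p=\nu\cdot e_p$. Since $\square\nu_p=|\II|^2\nu_p$,
\[
\square u+e_1\cdot\nabla u=(2|\II|^2-1)u-2E|\nabla\nu_p|^2-2E\nu_p\,e_1\cdot\nabla\nu_p\le(2|\II|^2-\tfrac12)u\,.
\]
By \eqref{eq:parts} and the divergence theorem, $\int(\frac12-2|\II|^2-|H|)u\psi\,d\mu\le C\int u[\psi]\,d\mu$ for any $\psi\geq0$ supported in $\{\rr\geq10n\}$. The factor on the left is at least $\frac14$ there. Let $\psi$ be the product of $\phi$ and a cut-off function with bounded derivatives which is supported in that set and equals one outside $G=\{\rr\le10n+4\}$. Summing over $p$,
\begin{equation}\label{eq:II}
\int\phi\,d\mathfrak t\le C\int[\phi]\,d\mathfrak t+C\int_G\phi E\,d\mu\,.
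\end{equation}

Both \eqref{eq:I} and \eqref{eq:II} pass to the limit. In the limit, $\mathfrak d$ and $\mathfrak t$ are uniformly bounded on unit cylinders, by \eqref{eq:tail} and because $\frac45>\frac12$. So we may let the cut-off function $\xi$ tend to one and take $\phi=\phi_L$. As $[\phi_L]\le C\phi_L/L$, we obtain for large $L$
\begin{equation}\label{eq:final}
\int\phi_L\,d\mathfrak d\le\frac CL\int\phi_L\,d\mathfrak t\le\frac CL\int_G\phi_LE\,d\mu\,.
\end{equation}
If $G$ were empty, the limit would be smooth with $\mathfrak d=\mathfrak t=0$, and hence static. Then $\vartheta(0,t)\geq\frac\pi4$ for all $t$, contrary to \eqref{eq:tail}. So $G\neq\emptyset$.

Suppose that there were $R$ and $\e>0$ such that $\int_{P(X,R)}E^{-1}d\mathfrak d\geq\e$ for all $X\in G$. Covering $G$ by unit cylinders would give $\int_G\phi_LE\,d\mu\le C(R,\e)\int\phi_L\,d\mathfrak d$, where the right side is finite and positive. This contradicts \eqref{eq:final} for large $L$. So there are $Y_j\in G$ such that $\int_{P(Y_j,j)}E^{-1}d\mathfrak d\to0$.

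A diagonal sequence of translates of the $\M^i$ therefore has $\rr(0)\le10n+5$ and $\int|\vec H-e_1^\perp|^2d\mu\to0$ on compact sets. Its limit satisfies $\omega\le\mu$. If this limit has a singular point, Corollary \ref{cor:bubble} provides a minimal hypersurface. Otherwise it is a smooth, non-flat translator, and we conclude by Lemma \ref{lem:pick}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ancient}]
Neither alternative is affected by a translation, so we may assume that $0\in\M$ and $\II(0)\neq0$. Suppose that (2) fails, and let $r_i\to\infty$. As in Section \ref{sec:singularities}, the monotonicity formula and Corollary \ref{cor:bubble} show that a subsequence of $r_i^{-1}\M$ converges smoothly in $\{t<0\}$ to a non-empty, embedded shrinker. If it were flat, it would be a single hyperplane with multiplicity, and Proposition \ref{prop:front} would yield (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:slab}]
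We may assume that $T<\infty$. Blow-downs lie in a hyperplane, so alternative (2) of Theorem \ref{thm:ancient} holds. Since the limit is not flat, the curvature bound keeps $r_i$ away from zero and the slab keeps $r_i$ bounded. So no dilation is needed, and $t_i\to-\infty$ because the limit is defined for all time.
\end{proof}

\end{document}
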